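# A constant threshold for computation with adversarial errors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every Boolean circuit can be simulated, with small overhead, while an adversary corrupts a fresh constant fraction of all bits after every time step. The best previous scheme with polynomial overhead tolerates a fraction $2^{-O((\log N)^{2/3})}$ of its $N$ bits. For circuits of width $k$ and any constant $\gamma>0$, we obtain a constant fraction with width $k^{1+\gamma}$ and slowdown $O(\log k)$, or with width $(1+\gamma)k$ and slowdown $k^\gamma$. The first scheme also runs on a fixed bounded-degree network, where it tolerates any constant fraction below $1/2$.

## 1. Introduction

### The problem

A circuit of *width* $N$ acts on $N$ bits in layers. A *layer* partitions the bits into groups of at most three and applies an arbitrary map to each group. After every layer, an all-knowing adversary flips up to $\varepsilon N$ bits of its choice. No bit is protected, including idle bits and bits used for error correction. Inputs and outputs must therefore be encoded.

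**Definition.** A *scheme* for $k$ bits with width $N$, slowdown $\tau$ and threshold $\varepsilon$ consists of the following.

- A linear map $\mathrm{Enc}:\{0,1\}^k\to\{0,1\}^N$ and a number $\delta\ge\varepsilon$, such that encodings of distinct inputs differ in more than $2\delta N$ bits.
- For every layer $f$ on $k$ bits, a circuit of width $N$ and depth at most $\tau$. Started within $\delta N$ bits of $\mathrm{Enc}(x)$, it must end within $\delta N$ bits of $\mathrm{Enc}(f(x))$, whatever the adversary does.

These circuits compose, so any circuit of depth $T$ is simulated in depth $\tau T$. The encoding does not depend on the circuit.

Can the threshold be a constant, with polynomial overhead? This is the analogue for computation of the existence of codes that correct a constant fraction of worst-case errors.

### Previous work

The constant-fraction model appears in this form in a talk of Harrow, Hastings and Rao [HHR]. Von Neumann's repetition method [vN] handles random errors, but an adversary defeats it with $N/k$ flips. Spielman's scheme [Sp] withstands about $N^{1/4}$ adversarial errors (see the comparison in [ABGNV]). Gál and Szegedy [GS] tolerate many more, but their input encoding depends on the circuit and may contain the answer. Romashchenko [Ro] tolerates a constant fraction in a related model, with exponential overhead.

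The state of the art is due to Anshu, Breuckmann, Golowich, Nguyen and Vazirani [ABGNV]. In the table, $Q=2^{O((\log N)^{2/3})}$.

| Scheme | Width | Slowdown | Threshold |
|---|---|---|---|
| [ABGNV] | $kQ$ | $Q$ | $1/Q$ |
| [ABGNV], error detection only | $k^{1+\gamma}$ | $(\log k)^{O(1/\gamma)}$ | $(\log k)^{-O(1/\gamma)}$ |
| **Theorem 1** | $k^{1+\gamma}$ | $O(\log k)$ | constant |
| **Theorem 2** | $(1+\gamma)k$ | $k^\gamma$ | constant |

To my knowledge, no scheme with polynomial width and constant threshold was known, for any slowdown.

### Results

**Theorem 1.** For every $\gamma>0$ there is $\varepsilon>0$ such that, for all large $k$, there is a scheme with width at most $k^{1+\gamma}$, slowdown $O(\log k)$ and threshold $\varepsilon$.

**Theorem 2.** For every $\gamma>0$ there is $\varepsilon>0$ such that, for all large $k$, there is a scheme with width at most $(1+\gamma)k$, slowdown at most $k^\gamma$ and threshold $\varepsilon$.

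In both theorems, compiling, encoding and decoding take deterministic polynomial time.

The third result concerns synchronous networks. In each round, every node computes a new state from its own state and those of its neighbours. The update rule may depend on the node and the round, and cannot be corrupted. Before every round, and after the last, the adversary overwrites the states of some nodes.

**Theorem 3.** Fix $\gamma>0$ and $\phi<1/2$. For all large $k$ there is a bounded-degree network of $N\le k^{1+\gamma}$ nodes, each with $O(1)$ bits of state, that simulates every circuit of width $k$ and depth $T$ in $O(T\log k)$ rounds, even if $\phi N$ nodes are overwritten each time. The network, encoder and decoder do not depend on the circuit.

The constant $1/2$ is optimal, since overwriting $\lceil N/2\rceil$ nodes can make any two initial configurations identical.

### Method and credit

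The plan has a parallel in the work of Fischer and Parter [FP] on communication against a mobile edge adversary. They observe that a transfer is safe when each receiver needs whole codewords from only a few sources. To tolerate a constant fraction of faulty edges, they split all-to-all communication into $\log n$ such transfers and decode after each one. Their nodes compute reliably, whereas here the decoder is itself under attack.

We split a *computation* into steps that each combine a bounded number of permuted codewords. We arrange that every intermediate word lies in a code whose errors can be halved in constant depth. Two constructions make this possible.

1. **Folding** (Lemma 8) applies an arbitrary linear map to encoded data in logarithmically many steps, without ever unencoding it. It resembles the sum-check protocol [LFKN].
2. **Sequential reading** (Lemma 11) extracts the message bits of any binary code with a suitable 2-group symmetry, again without unencoding it.

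Tensor codes with degree reduction and routing along one axis at a time are used in [Sp, ABGNV]. Expander decoding is from [SS, Ze]. Tan and Zhu [TZ], following [GL, GTZ], used characters to construct LDPC codes with a multiplication property, linear distance and almost linear dimension. Section 3 gives a variant designed to survive folding. Constant-rate multiplicative codes appear in [M1, M2]; we do not need them. A multiplication property alone permits only boundedly many multiplications. Folding supplies the fault-tolerant degree reduction needed to continue.

## 2. Repairable codes and programs

Constants, including those in $O(\cdot)$, may depend on $\gamma$ and $\phi$ but never on $k$. All fields have constant size and characteristic two. We write $\operatorname{dist}$ for relative Hamming distance.

A map between words is *local* if each output symbol depends on $O(1)$ input symbols and each input symbol affects $O(1)$ output symbols. A linear code $C$ is *repairable* if there are a local map $R$ and a constant $\delta_0>0$ such that
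$$\operatorname{dist}(RX,Y)\le\tfrac12\operatorname{dist}(X,Y)\quad\text{whenever }Y\in C\text{ and }\operatorname{dist}(X,Y)\le\delta_0 .$$
Then $R$ fixes codewords, so distinct codewords are more than $\delta_0$ apart. Iterating $R$ decodes in polynomial time.

A *$\lambda$-expander* is a regular multigraph whose normalized adjacency operator $P$ has all nontrivial eigenvalues in $[-\lambda,\lambda]$. For every constant $\lambda>0$, explicit bounded-degree $\lambda$-expanders exist on any number of vertices ([Al]; for bounded sizes use complete graphs with loops). A vertex set $A$ of density $\beta$ satisfies
$$\mathbb E\,(P1_A-\beta)^2\le\lambda^2\beta,\qquad \mathbb E\,(P1_A)^2\le\beta^2+\lambda^2\beta. \tag{1}$$

**Lemma 4.** Repetition codes of all lengths are repairable. The tensor product of two repairable codes is repairable, with constants depending only on theirs.

*Proof.* For repetition, replace each symbol by the plurality of its neighbours in a $\frac14$-expander. If the error is $\eta\le1/16$, then by (1) the new error is at most $4(\eta^2+\eta/16)\le\eta/2$.

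For the product, let $\delta_0\le1$ work for both factors, and fix $r$ with $2^r\ge8/\delta_0$. Repair all rows $r$ times, then all columns $r$ times. This map is local.

Let the initial error be $\eta\le\delta_0^2/2$. Call a row *heavy* if its initial error exceeds $\delta_0$. The fraction of heavy rows is $\beta\le\eta/\delta_0\le\delta_0/2$. After the row repairs, let $\eta_j$ be the fraction of entries of column $j$ that are wrong and lie outside heavy rows. Then $\mathbb E_j\eta_j\le2^{-r}\eta$.

At most a fraction $2^{1-r}\eta/\delta_0$ of the columns have $\eta_j>\delta_0/2$. Every other column has error at most $\beta+\eta_j\le\delta_0$, which the column repairs divide by $2^r$. The final error is at most
$$2^{1-r}\eta/\delta_0+2^{-r}(\eta/\delta_0+2^{-r}\eta)\le 2^{2-r}\eta/\delta_0\le\eta/2.\qquad\blacksquare$$

A *program* acts on $O(1)$ registers, each holding a word of length $\Theta(m)$ for a common parameter $m$. It is a sequence of local maps, called *steps*. We require that in an error-free run on an intended input, each register always lies in a repairable code. That code may depend on the register and the time, but not on the input. All constants must be uniform over time.

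**Lemma 5.** A program with $s$ steps can be implemented by a circuit of width $N=\Theta(m)$ and depth $O(s)$ with the following property. For every sufficiently small constant $\delta$ there is a constant $\varepsilon\in(0,\delta]$ such that at most $\delta N$ wrong input bits lead to at most $\delta N$ wrong output bits, despite $\varepsilon N$ flips per layer. Besides the registers, the circuit needs only the scratch space to evaluate one step or one repair map.

*Proof.* A local map can be evaluated in constant depth and linear scratch space: reset the scratch, copy the inputs, evaluate each output symbol separately, and write the results back. Replace each step by a gadget that performs the step, repairs each register in turn $r$ times, and sets all unused bits to zero.

Suppose the gadget receives at most $\delta N$ wrong bits and suffers no new flips. After the step, at most $c\delta N$ symbols are wrong, for a constant $c$. For small $\delta$, this is within the repair radius of every register. The repairs leave at most $2^{-r}c\delta N$ wrong symbols. Choose the constant $r$ so that these account for at most $\delta N/2$ bits.

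The gadget has constant depth $d$, so one flip changes at most $3^d$ output bits. Fix the flips that the adversary actually makes, and insert them one at a time. Together they change at most $d3^d\varepsilon N$ output bits. Take $\varepsilon=\delta/(2d3^d)$ and induct on the steps. $\blacksquare$

It therefore suffices to design error-free programs.

## 3. A code that can be multiplied and folded

Fix an integer $D\ge5$. Let $\ell=2^{14}$, fix a prime $p\ge2^{8\ell(2D+1)}$, and put $\rho=p/2^{8\ell}$. Then $p\le\rho^{1+1/(2D)}$. The alphabet is $F=\mathbb F_{2^{p-1}}$, which contains a primitive $p$-th root of unity $\omega$.

Given a large integer $K$, let $t=O(\log K)$ be the least integer with $\rho^t\ge K$. Let $G=\mathbb F_{p^t}$, let $\alpha$ generate $G^\times$, and let $\operatorname{Tr}:G\to\mathbb F_p$ be the trace. The characters
$$\chi_a(z)=\omega^{\operatorname{Tr}(az)}\qquad(a\in G)$$
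form a basis of $F^G$, and $\chi_a\chi_b=\chi_{a+b}$. For $v\in\mathbb F_p$, let $|v|$ be the smallest absolute value of an integer representing $v$.

### Directions

For $u_1,\dots,u_\ell\in G$, let $H$ be the multiset $\{u_i\alpha^j:1\le i\le\ell,\ 0\le j<t\}$. We choose the $u_i$ so that
$$\Pr_{h\in H}[\operatorname{Tr}(ah)=0]\le 2/\ell=2^{-13}\qquad\text{for all }a\ne0. \tag{2}$$

To see that this is possible, pick the $u_i$ at random. Since $1,\alpha,\dots,\alpha^{t-1}$ is a basis of $G$, the vector $(\operatorname{Tr}(ah))_{h\in H}$ is uniform in $\mathbb F_p^{\ell t}$ for each $a\neq0$. It has at least $2t$ zeros with probability at most $2^{\ell t}p^{-2t}$. The union bound over $a$ gives $(2^\ell/p)^t<1$. Exhaustive search finds a good choice in time polynomial in $K$.

### The ambient code

We store a function on $G$ in $|H|$ identical copies, as a word on $\Omega=G\times H$. Since $p^t\le(\rho K)^{1+1/(2D)}$,
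$$|\Omega|=\ell tp^t=O(K^{1+1/D}). \tag{3}$$
With this convention, define
$$L=\operatorname{span}\{\chi_a:\ |\operatorname{Tr}(ah)|\le p/4\text{ for all }h\in H\}\subseteq F^\Omega .$$

**Lemma 6.** $L$ is repairable.

*Proof.* For $Y\in L$, $z\in G$ and $h\in H$, the function $x\mapsto Y(z+xh)$ on $\mathbb F_p$ lies in
$$\mathrm{RS}=\operatorname{span}\{x\mapsto\omega^{vx}:|v|\le p/4\}.$$
A nonzero word of $\mathrm{RS}$ is $\omega^{-\lfloor p/4\rfloor x}$ times a nonzero polynomial in $\omega^x$ of degree less than $p/2$. Hence $\mathrm{RS}$ has distance greater than $p/2$ and corrects up to $p/4$ errors.

The repair map has two phases, both local.

1. For each $z$, apply the repetition repair five times to the copies $\{z\}\times H$. Call the result $X'$.
2. For each $(z,h)$, decode $x\mapsto X'(z+xh,h)$ to a nearest word of $\mathrm{RS}$, and output its value at $x=0$.

Let the initial error be $\eta\le2^{-17}$. Let $Z\subseteq G$ be the set of points at which more than $1/16$ of the copies are wrong. Its density is $\beta\le16\eta$. After phase 1, the set $E\subseteq\Omega$ of errors outside $Z\times H$ has density at most $\eta/32$.

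Phase 2 can fail at $(z,h)$ only if more than $1/8$ of the positions read lie in $E$, or more than $1/8$ lie in $Z\times H$. For uniform $(z,h)$, the first event has probability at most $\eta/4$, by Markov's inequality.

For the second, put $g_h(z)=\mathbb E_x1_Z(z+xh)$ and use the complex Fourier transform on $G$. Averaging along $h$ keeps exactly the frequencies $a$ with $\operatorname{Tr}(ah)=0$. By Parseval and (2),
$$\mathbb E_{h,z}\,g_h(z)^2=\sum_a|\widehat{1_Z}(a)|^2\Pr_h[\operatorname{Tr}(ah)=0]\le\beta^2+2^{-13}\beta .$$
So the second event has probability at most
$$64(\beta^2+2^{-13}\beta)\le2^{10}\eta\,(16\eta+2^{-13})\le\eta/4.\qquad\blacksquare$$

### Multiplication

For $r\in\{1,2,4\}$, define the Bohr sets and codes
$$A_r=\{a:\ |\operatorname{Tr}(au_i\alpha^j)|\le rp/16\ \text{ for }1\le i\le\ell,\ 0\le j<2t\},\qquad V_r=\operatorname{span}\{\chi_a:a\in A_r\}.$$
The range of $j$ is twice as long as in $H$; folding will use this slack. We have $\mathbf 1\in V_1\subseteq V_2\subseteq V_4\subseteq L$. For $r=1,2$, we have $A_r\pm A_r\subseteq A_{2r}$, so the pointwise product of two words of $V_r$ lies in $V_{2r}$.

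Also $\dim V_1\ge K$. Indeed, classify each $a\in G$ by the $2\ell t$ numbers $\lfloor16\operatorname{Tr}(au_i\alpha^j)/p\rfloor$, with traces represented in $\{0,\dots,p-1\}$. Some class has at least $p^t/16^{2\ell t}=\rho^t\ge K$ elements. Subtracting one of its elements maps this class into $A_1$.

Choose a $K$-dimensional subspace of $V_1$ containing $\mathbf 1$, and an information set $I\subseteq G$ for it. This gives words $e_i\in V_1$, for $i\in I$, with
$$|I|=K,\qquad e_i(i')=[i=i']\ \text{ for } i'\in I,\qquad\sum_{i\in I}e_i=\mathbf 1 . \tag{4}$$

### Folding

Define the *fold* by
$$(SX)(z)=\sum_{x\in\mathbb F_p}X(\alpha z+x).$$
Applied to each of the $|H|$ copies, it is a local map.

**Lemma 7.** For $0\le j\le t$ we have $S^jV_4\subseteq L$. Moreover, $S^t\chi_0=\mathbf 1$, and $S^t\chi_a=0$ for $a\ne0$.

*Proof.* We have $S\chi_a=\chi_{a\alpha}\sum_x\omega^{x\operatorname{Tr}(a)}$. Since $p=1$ in $F$, this equals $\chi_{a\alpha}$ if $\operatorname{Tr}(a)=0$, and it is zero otherwise. So $S^j\chi_a$ is either $\chi_{a\alpha^j}$ or zero.

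If $a\in A_4$, $j\le t$ and $h=u_i\alpha^{j'}\in H$, then $j+j'<2t$. Hence $|\operatorname{Tr}(a\alpha^jh)|\le p/4$, which proves the first claim.

Finally, $S^t\chi_a\neq0$ exactly when $\operatorname{Tr}(a\alpha^j)=0$ for all $0\le j<t$, that is, when $a=0$. $\blacksquare$

**Lemma 8.** Let $\Phi:V_2\to V_1$ be any linear map and let $W$ be a repairable code. A program of $t+2$ steps applies $\Phi\otimes\mathrm{id}$ to any word of $V_2\otimes W$. It uses one spare axis indexed by $\Omega$, along which the input and output are constant. All its intermediate words lie in $L\otimes L\otimes W$.

*Proof.* Write the input as $\sum_{a\in A_2}\chi_a\otimes\mathbf 1\otimes Y_a$, where $Y_a\in W$ and the second axis is the spare one. Multiply it pointwise by the fixed array
$$\sum_{b\in A_2}\chi_{-b}\otimes\Phi\chi_b\otimes\mathbf 1 .$$
This is one local step, with the entries of the array built into the gates. The result is
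$$\sum_{a,b\in A_2}\chi_{a-b}\otimes\Phi\chi_b\otimes Y_a\ \in\ V_4\otimes V_1\otimes W .$$

Now fold the first axis $t$ times. By Lemma 7, every intermediate word lies in $L\otimes L\otimes W$, which is repairable by Lemmas 4 and 6. Only the terms with $a=b$ survive, leaving $\sum_a\mathbf 1\otimes\Phi\chi_a\otimes Y_a$. Swap the first two axes. $\blacksquare$

The spare axis is cheap when the data already occupy many axes.

## 4. Logarithmic slowdown

Encode an array $x\in F^{I^d}$ as
$$\langle x\rangle=\sum_{i_1,\dots,i_d}x(i_1,\dots,i_d)\,e_{i_1}\otimes\dots\otimes e_{i_d}.$$
By (4), this word agrees with $x$ on $I^d$. If $x$ does not depend on some index, then $\langle x\rangle$ is constant along that axis.

**Proposition 9.** Let $1\le d\le D$, and let $f$ be a layer on bits indexed by $I^d$. A program of $O(\log K)$ steps maps $\langle x\rangle\otimes\mathbf 1\otimes\mathbf 1$ to $\langle f(x)\rangle\otimes\mathbf 1\otimes\mathbf 1$ for every binary $x$. All its registers stay in $L^{\otimes(d+2)}$, and its auxiliary registers start and end at zero.

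*Proof.* We work with encoded arrays on $I^{d+1}$ and keep axis $d+2$ as the spare. We view $x$ as an array that does not depend on index $d+1$.

*Arithmetic.* Loading a fixed array, copying, adding and permuting axes each take one step.

To apply a $K\times K$ matrix $M$ along an axis, use Lemma 8 with $\Phi v=\sum_{i,i'}M_{ii'}v(i')e_i$.

To multiply arrays $y$ and $y'$ pointwise, first multiply their encodings. The product lies in $V_2^{\otimes(d+1)}$ and agrees with $yy'$ on $I^{d+1}$. Then use Lemma 8 with $\Phi v=\sum_iv(i)e_i$ on each axis, which gives $\langle yy'\rangle$.

Each of these operations takes $O(\log K)$ steps.

*Permutations of one coordinate.* Suppose we want the array $x'(u,j)=x(u,\pi_u(j))$, where $u\in I^{d-1}$ and each $\pi_u$ permutes $I$. Multiply $x(u,i)$ by the fixed array $(u,i,j)\mapsto[i=\pi_u(j)]$. Apply the all-ones matrix along the $i$-axis. The entry at $(u,i,j)$ is now $x(u,\pi_u(j))$, so swapping the $i$- and $j$-axes gives $x'$. The other coordinates are handled in the same way.

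*Arbitrary permutations.* Every permutation of $I^d$ is a product of $2d-1$ permutations that each change only one coordinate. This is the classical routing argument [Be], as follows.

Draw an edge from $u$ to $u'$ for each required move $(i,u)\mapsto(i',u')$. This gives a $K$-regular bipartite multigraph on two copies of $I^{d-1}$. By König's theorem, it has a proper edge colouring with colour set $I$. Route a move of colour $c$ as
$$(i,u)\to(c,u)\to(c,u')\to(i',u').$$
The middle stage permutes $I^{d-1}$ for each $c$. Decompose it by induction, in parallel for all $c$.

*The layer.* Let $\pi$ cyclically permute the bits within each group of $f$. Then $f(x)$ at position $j$ is a Boolean function of $x(j)$, $x(\pi j)$ and $x(\pi^2j)$. Hence there are fixed binary arrays $c_J$ with
$$f(x)=\sum_{J\subseteq\{0,1,2\}}c_J\prod_{r\in J}(x\circ\pi^r).$$
Evaluating this takes $O(1)$ of the operations above. $\blacksquare$

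**Proof of Theorem 1.** Take $D>4/\gamma$, $d=D$ and $K=\lceil k^{1/D}\rceil$. Pad $x$ with zeros to $K^D$ bits. Let $\mathrm{Enc}(x)$ be $\langle x\rangle\otimes\mathbf 1\otimes\mathbf 1$, written in an $\mathbb F_2$-basis of $F$, with all other bits zero.

Apply Lemma 5 to Proposition 9. The slowdown is $O(\log k)$. By (3), the width is
$$O(|\Omega|^{D+2})=O(K^{D+4})=O(k^{1+4/D}).$$
Repairable codes have constant relative distance, so the distance condition holds for small $\delta$. $\blacksquare$

## 5. Width $(1+\gamma)k$

We keep the data in a memory of rate close to one, and use Proposition 9 to process a small part at a time. The difficulty is to read from this memory safely.

### The memory

**Lemma 10.** For every $\theta\in(0,1/2]$ there is a constant $\Delta$ with the following property. For each $s\ge1$ there are a group $\Gamma$ of order $2^{8s}$ and a binary linear code $C$ on $\Gamma\times[\Delta]$ such that:

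- $C$ has rate at least $1-\theta$;
- $C$ is invariant under left multiplication by $\Gamma$;
- both $C$ and its $F$-span $C_F$ are repairable.

*Proof.* The kernel of $\mathrm{SL}_3(\mathbb Z)\to\mathrm{SL}_3(\mathbb Z/2)$ has finite index, so it has Kazhdan's property (T). Hence the Cayley graphs of its finite quotients, for a fixed finite symmetric generating set, have a uniform spectral gap [Lu, Chapters 3–4]. Let $\Gamma$ be its image in $\mathrm{SL}_3(\mathbb Z/2^{s+1})$, which has order $2^{8s}$. Adding the identity as a generator and taking a graph power gives a $\lambda$-expander with generators $g_1,\dots,g_\Delta$. We can make $\lambda$ as small, and $\Delta$ as large, as we like, independently of $s$.

By the Gilbert–Varshamov bound, there is $\sigma=\sigma(\theta)>0$ such that, for all large $\Delta$, some binary linear code $C_0$ of length $\Delta$ has rate at least $1-\theta/2$ and distance greater than $2\sigma\Delta$. Take $\lambda^2\le\sigma^3/4$.

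View $(g,j)$ as an edge from the left vertex $g$ to the right vertex $gg_j$. Let $C$ consist of the edge labellings whose $\Delta$ bits at every vertex, ordered by $j$, lie in $C_0$. Invariance is immediate, and counting constraints gives the rate. The code $C_F$ is defined in the same way from the $F$-span of $C_0$, which has the same distance as $C_0$.

To repair either code, decode at all left vertices and then at all right vertices [Ze]. Let the initial error be $\eta\le\sigma^4/4$. The left vertices that decode wrongly form a set $A$ of density $\beta\le\eta/\sigma$. A right vertex then decodes wrongly only if more than a fraction $\sigma$ of its edges meet $A$. By (1), the final error is at most
$$(\beta^2+\lambda^2\beta)/\sigma^2\le\eta^2/\sigma^4+\lambda^2\eta/\sigma^3\le\eta/2.\qquad\blacksquare$$

From now on, $K=\dim C$.

**Lemma 11.** There are a basis $b_1,\dots,b_K$ of $C$ and linear maps $\Psi_1,\dots,\Psi_K$ such that
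$$\Psi_ib_i=\mathbf 1,\qquad\Psi_ib_j=0\quad(j>i).$$
Each $\Psi_i$ is a composition of at most $8s+1$ local linear maps, all but the last of which preserve $C$.

*Proof.* Since $\Gamma$ is a 2-group, it has a chain $1=\Gamma_0<\dots<\Gamma_{8s}=\Gamma$ in which every index is two. Pick $a_r\in\Gamma_r\setminus\Gamma_{r-1}$. The map $1+a_r$, which adds a word to its translate by $a_r$, is local and preserves $C$.

Let $U$ be any nonzero subspace of $C$. Starting from $Q_0=\mathrm{id}$, we construct maps $Q_r$ such that $Q_rU$ is nonzero and consists of $\Gamma_r$-invariant words.

- If $(1+a_r)Q_{r-1}U=0$, then $a_r$ already fixes every word of $Q_{r-1}U$. Set $Q_r=Q_{r-1}$.
- Otherwise set $Q_r=(1+a_r)Q_{r-1}$. For a $\Gamma_{r-1}$-invariant word $v$, the word $v+a_rv$ is the sum of its translates over $\Gamma_r/\Gamma_{r-1}$. It is therefore $\Gamma_r$-invariant.

The words of $Q_{8s}U$ are constant on each set $\Gamma\times\{j\}$. Choose $j$ such that they do not all vanish there. Follow $Q_{8s}$ by the local map that, for every $g$, copies position $(g,j)$ to all of $\{g\}\times[\Delta]$. The composition maps $U$ onto $\{0,\mathbf 1\}$.

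Now put $U_1=C$. Given $U_i\neq0$, let $\Psi_i$ be the map just constructed for $U_i$. Choose $b_i\in U_i$ with $\Psi_ib_i=\mathbf 1$, and put $U_{i+1}=U_i\cap\ker\Psi_i$. The dimension drops by one each time, so the $b_i$ form the required basis. $\blacksquare$

These identities extend $F$-linearly to $C_F$.

### Moving data between the codes

Build the code of Section 3 for this value of $K$, and identify $I$ with $[K]$. Our working words lie in tensor products of $C_F$, $L$ and repetition codes. They will have either $D$ axes of length at most $2K$, or at most $D-1$ axes of length $O(K^{1+1/D})$. So their lengths are bounded by some $m=\Theta(K^D)$.

A working register stores a word of length $n'$ in $\lceil m/n'\rceil$ copies. Its contents lie in a repairable code by Lemma 4.

Inserting or deleting an axis along which the word is constant is a local step. Indeed, if the shorter word has length $n'$, then each of its positions has between $m/n'$ and $2m/n'$ copies in both representations. So each new copy can read one old copy, with no old copy read more than twice.

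We obtain three operations along any axis.

- **Write.** Given $Y$, add $b_i\otimes Y$ or $e_i\otimes Y$ to another register. Insert a constant axis, multiply pointwise by the fixed word, and add. This takes $O(1)$ steps.

- **Read.** Given $X=\sum_jb_j\otimes Y_j$, obtain $Y_i$ while keeping $X$. Working on copies, apply $\Psi_1$ along the axis to get $\mathbf 1\otimes Y_1$. Subtract $b_1\otimes Y_1$ from a copy of $X$, apply $\Psi_2$ to get $\mathbf 1\otimes Y_2$, and continue up to $i$. By Lemma 11, the fibres along this axis always lie in $C_F$ or in a repetition code. This takes $O(K\log K)$ steps.

  If instead $X=\sum_je_j\otimes Y_j$, use Lemma 8 with $\Phi v=v(i)\mathbf 1$.

- **Convert.** Change $\sum_jb_j\otimes Y_j$ into $\sum_je_j\otimes Y_j$, or back, by $K$ reads and writes. This takes $O(K^2\log K)$ steps.

### Proof of Theorem 2

Assume $\gamma\le1$. Take $D>14/\gamma$, and take $\theta$ with $(1-\theta)^{-D}\le1+\gamma/2$. We choose $s$, and hence $K$, at the end.

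Split the data into $B=\lceil k/K^D\rceil$ *blocks* of $K^D$ bits, padding with zeros. Encode each block in $C^{\otimes D}$, using the basis of Lemma 11, and store it once in its own binary register. With all other bits zero, this defines $\mathrm{Enc}$. A *page* is obtained by fixing a block and the first four indices, so there are $BK^4$ pages.

Given a layer, assign each of its gates to a triple of distinct pages containing the bits of that gate. The gates act on disjoint bits, so we may process the triples one at a time, as follows.

1. For each page of the triple, copy its block to a working register and extract the encoded page by four reads. Write it back to the same place, which erases it from the block in characteristic two.
2. Convert the $D-4$ axes of each page to the basis $(e_i)$. Write the three pages along one new axis, using $e_1,e_2,e_3$.
3. Insert two constant axes, and apply the assigned gates by Proposition 9 with $d=D-3$. Delete the two axes again.
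4. Read the three new pages, convert them back, and write them into their blocks.

Words that involve $L$ have at most $D-1$ axes, as promised. Words added to a block are binary in an error-free run, so we may transfer them by any map $F\to\mathbb F_2$ that fixes $0$ and $1$. The whole layer takes $O(B^3K^{14}\log K)$ steps.

Each step touches at most one block, and Lemma 5 repairs one register at a time. So the working registers and the scratch space occupy at most $cK^D$ bits, where $c$ depends on $D$ and $\theta$ but **not on $B$**. The total width is at most
$$(k+K^D)(1-\theta)^{-D}+cK^D\le(1+\gamma/2)k+(c+2)K^D .$$

Choose the largest $s$ with $(c+2)K^D\le\gamma k/2$. The width is then at most $(1+\gamma)k$. Consecutive values of $K$ differ by a factor of at most $2^9$, so $K^D=\Theta(k)$ and $B=O(1)$.

We therefore have a program on $O(1)$ registers of length $\Theta(k)$. Lemma 5 gives a constant threshold and slowdown $O(k^{14/D}\log k)$, which is at most $k^\gamma$ for large $k$. Distinct inputs differ in some block, so their encodings differ in $\Omega(k)$ bits. $\blacksquare$

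## 6. A fixed network

**Proof of Theorem 3.** Use the program from Theorem 1. Place one node at each of the $N$ points of $\Omega^{D+2}$, holding that point's symbol of every register.

Every step is a pointwise operation, a fold along an axis, or a permutation of the axes. Every repair is the fixed repair map of $L^{\otimes(D+2)}$. These use $O(1)$ wiring patterns, none of which depends on the simulated circuit. So a single bounded-degree network can perform any step, followed by $r$ repairs, in one round.

As in Lemma 5, for suitable constants $r$ and $\varepsilon$, a round reduces $2\varepsilon N$ wrong nodes to at most $\varepsilon N$. This network thus tolerates $\varepsilon N$ overwritten nodes per round.

We raise the threshold using committees, in the manner of Bracha [Br]. Put a $\lambda$-expander on the same nodes, with $\lambda^2\le\varepsilon(1/2-\phi)^2$. The *committee* of $v$ is its multiset of expander neighbours, and each member stores a copy of the state of $v$. To update that copy, a member reads all copies of every state that $v$ needs. It takes pluralities, with a fixed rule for ties, and applies the update rule of $v$. Degrees and state sizes remain bounded, and all members compute the same new state.

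Suppose the adversary overwrites a set of density at most $\phi$. By (1) and Chebyshev's inequality, it controls half or more of a committee for at most a fraction $\lambda^2/(1/2-\phi)^2\le\varepsilon$ of the nodes. The plurality values therefore form a run of the original network with at most $\varepsilon N$ overwritten nodes per round. Taking pluralities and decoding recovers the output. $\blacksquare$

## 7. What remains open

The constants have not been optimized, and the thresholds in Theorems 1 and 2 are very small and depend on $\gamma$. Each of these theorems pays a factor $k^\gamma$ in one resource, whereas [ABGNV] pays $2^{O((\log N)^{2/3})}$ in both for a vanishing threshold. I do not know whether a constant threshold is possible with polylogarithmic overhead in width and depth at once. The results here are classical; for quantum circuits, [BGV] tolerates a fraction $N^{-o(1)}$.

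## References

- [ABGNV] A. Anshu, N. P. Breuckmann, L. Golowich, Q. T. Nguyen, U. Vazirani. Classical adversarial fault-tolerance and PCPs. FOCS 2026; arXiv:2608.16860.
- [Al] N. Alon. Explicit expanders of every degree and size. *Combinatorica*, 2021.
- [Be] V. E. Beneš. *Mathematical Theory of Connecting Networks and Telephone Traffic*. Academic Press, 1965.
- [BGV] N. P. Breuckmann, L. Golowich, U. Vazirani. Fault-tolerant quantum computation with adversarial errors. FOCS 2026; arXiv:2608.16857.
- [Br] G. Bracha. An $O(\log n)$ expected rounds randomized Byzantine generals protocol. *J. ACM*, 1987.
- [FP] O. Fischer, M. Parter. All-to-all communication with mobile edge adversary: almost linearly more faults, for free. arXiv:2505.05735.
- [GL] L. Golowich, T.-C. Lin. Quantum LDPC codes with transversal non-Clifford gates via products of algebraic codes. STOC 2025.
- [GS] A. Gál, M. Szegedy. Fault tolerant circuits and probabilistically checkable proofs. Structure in Complexity Theory, 1995.
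- [GTZ] L. Golowich, I. Tamo, G. Zhu. Improved transversal non-Clifford gates from cup products. arXiv:2609.27801.
- [HHR] A. Harrow, M. Hastings, A. Rao. Computing with adversarial noise. Talk slides, stuff.mit.edu/people/aram/talks/12-adversarial.pdf.
- [LFKN] C. Lund, L. Fortnow, H. Karloff, N. Nisan. Algebraic methods for interactive proof systems. *J. ACM*, 1992.
- [Lu] A. Lubotzky. *Discrete Groups, Expanding Graphs and Invariant Measures*. Birkhäuser, 1994.
- [M1] Constant-query PCPs of length $O(n\log n)$ for Circuit-SAT via code-to-PCP holography. arXiv:2611.37771.
- [M2] Good multiplicative locally testable codes from coset complexes over matrix algebras. arXiv:2612.16305.
- [Ro] A. Romashchenko. Reliable computations based on locally decodable codes. STACS 2006.
- [Sp] D. Spielman. Highly fault-tolerant parallel computation. FOCS 1996.
- [SS] M. Sipser, D. Spielman. Expander codes. *IEEE Trans. Inform. Theory*, 1996.
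- [TZ] S. J. S. Tan, G. Zhu. Addressable transversal CCZ gates on almost good quantum LDPC codes and nearly optimal magic state protocols. arXiv:2611.23762.
- [vN] J. von Neumann. Probabilistic logics and the synthesis of reliable organisms from unreliable components. *Automata Studies*, 1956.
- [Ze] G. Zémor. On expander codes. *IEEE Trans. Inform. Theory*, 2001.
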